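# Precise representation growth of arithmetic groups, and the failure of meromorphic continuation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be an arithmetic group in characteristic zero with the congruence subgroup property. We prove that the number of irreducible representations of $\Gamma$ of dimension at most $N$ is asymptotic to $cN^\alpha(\log N)^{\beta-1}$. We give a geometric formula for $\alpha$ and describe the singularity of the representation zeta function at $\alpha$. For infinitely many $n$, the zeta function of $\mathrm{SL}_n(\mathbb Z)$ has no meromorphic continuation to any neighbourhood of $\alpha$. The exponent $\beta$ can differ between irreducible lattices in the same Lie group.

## 1. Introduction

Let $K$ be a number field and $\Sigma$ a finite set of places containing the archimedean ones. Let $G\ne1$ be a connected, simply connected semisimple $K$-group. As usual, we assume that no $K$-simple factor of $G$ is compact at all places of $\Sigma$. An *arithmetic group with CSP* is a subgroup $\Gamma\subset G(K)$ that is commensurable with $G(O_\Sigma)$ and has finite congruence kernel.

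Let $R_N(\Gamma)$ be the number of irreducible complex representations of dimension at most $N$. Let $\alpha=\alpha(\Gamma)$ be the abscissa of convergence of $\zeta_\Gamma(s)=\sum_\rho(\dim\rho)^{-s}$.

### Previous results

* Avni [Av] proved that $\alpha$ is rational. His proof gives $R_N(\Gamma)=N^{\alpha+o(1)}$.
* Avni, Klopsch, Onn and Voll [AKOV2] proved that $\alpha$ depends only on the absolute root system.
* Larsen and Lubotzky [LL, Theorem 8.1] proved $\alpha\ge1/15$. Improving on Aizenbud and Avni [AA], Budur [Bu] proved $\alpha(\mathrm{SL}_n(\mathbb Z))\le2$ for $n\geq3$. See [HSS] for other types.
* The value of $\alpha$, continuation of $\zeta_\Gamma$ past $\alpha$, and asymptotic formulae were known in types $A_1$ and $A_2$ [LL, AKOV1, AKOV3]. In these types $\alpha$ is a pole, of order 1 and 2 respectively. Blomer and Voll [BV] determined how far the continuation extends.

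For general $\Gamma$, [AKOV2, §1.2] poses the problem of finding finer asymptotics. It also asks whether $\zeta_\Gamma$ extends meromorphically past $\alpha$, and whether the order of the resulting pole depends only on the root system. We obtain the asymptotics and answer both questions negatively.

### New results

Let $\mathfrak g$ be a complex semisimple Lie algebra. For $x\in\mathfrak g^*((t))/\mathfrak g^*[[t]]$, let $2b(x)$ be the rank of the alternating form $\operatorname{Res}_{t=0}x([y,z])$ on $\mathfrak g[[t]]$. The pole order of $x$, which we call its *level*, is at most $b(x)$. Hence $X_b=\{x:b(x)=b\}$ is a finite-dimensional variety. Put
$$A(\mathfrak g)=\max_{b\ge1}\frac{1+\dim X_b}{b}-2 .$$
We will see that the maximum is attained. For a direct sum, $A$ is the maximum of its values on the summands.

**Theorem A.** *Let $\Gamma$ be an arithmetic group with CSP, and let $\mathfrak g$ be the complex Lie algebra of $G$.*

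1. *$\alpha(\Gamma)=A(\mathfrak g)$.*
2. *There is a nonempty finite sum $w(s)=\sum_j\bar c_jd_j^{-s}$, with $\bar c_j,d_j\in\mathbb Q_{>0}$, such that*
$$\zeta_\Gamma(s)=(s-\alpha)^{-w(s)}\,\Phi(s),$$
*where $\Phi$ is holomorphic on a neighbourhood of $\{\Re s\ge\alpha\}$ and $\Phi(\alpha)>0$.*
3. *Let $\beta=w(\alpha)$, a positive algebraic number. There is $c>0$ such that*
$$R_N(\Gamma)\sim c\,N^\alpha(\log N)^{\beta-1}.$$

Part 1 implies the rationality theorem of [Av] and the invariance theorem of [AKOV2]. Neither is used in the proof.

**Theorem B.** *There is a set $\mathcal N$ of integers, meeting $(N,901N]$ for every integer $N\ge31$, such that the following hold for $n\in\mathcal N$.*

1. *Let $K$ be any number field and $\Gamma\subset\mathrm{SL}_n(K)$ any $\Sigma$-arithmetic subgroup, for example $\mathrm{SL}_n(\mathbb Z)$. Then $\zeta_\Gamma$ has no meromorphic continuation to any neighbourhood of $\alpha$.*
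2. *For some $r$, the group $\mathrm{SL}_n(\mathbb C)^r$ contains two irreducible arithmetic lattices with CSP that have different exponents $\beta$.*

**Theorem C.** *Let $\Gamma$ be an arithmetic group with CSP, with $G$ absolutely simple.*

* *In type $B_2$, for example for $\mathrm{Sp}_4(\mathbb Z)$, we have $R_N(\Gamma)\sim cN^{3/4}$.*
* *In type $A_3$, for example for $\mathrm{SL}_4(\mathbb Z)$, we have $R_N(\Gamma)\sim cN^{2/3}\log N$.*

The case $A_3$ uses a local computation of Zordan [Zo]. We do not evaluate $A(\mathfrak g)$ in general, and we do not identify a specific element of $\mathcal N$.

The approximations in [Av, AKOV2] determine the nonconstant part of each Euler factor only up to a bounded multiple, which loses $\beta$. We determine its leading term exactly. The Clifford recursion in §5 adapts Avni's decomposition trees. The compactification in §3 follows the treatment of height zeta functions in [CT], and the analysis of the Euler product follows [dSG].

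## 2. Conventions and tools

In §§2–5, $G$ is a simply connected semisimple group over $\mathbb Q$ of dimension $d$. We fix a smooth affine model over $\mathbb Z$, with Lie ring $\mathfrak g$, and write $A=A(\mathfrak g_{\mathbb C})$.

The letter $k$ denotes a finite field with $q$ elements and sufficiently large characteristic $p$. Its ring of Witt vectors is $W(k)$. Implied constants are independent of $k$ and of all parameters in $k$.

Let $S$ be an algebraic $k$-group with Lie algebra $\mathfrak s$, and let $f\in\mathfrak s^*$. Write $B_f(y,z)=f([y,z])$. Let $\mathfrak s_f$ be the radical of $B_f$ and $2b(f)$ its rank. Put
$$\omega_S(s)=\sum_{f\in\mathfrak s^*(k)}q^{-(s+2)b(f)} .$$

For $Y>0$, we write $E\prec Y$ if there is a fixed $\delta>0$ such that $E$ is holomorphic in the strip $|\Re s-A|<\delta$ and satisfies $|E(s)|\ll(1+|s|)q^{-\delta}Y$ there. We often use two remarks about a sum of positive terms $cD^{-s}$ with $\log D=O(\log q)$:

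* The sum is $\prec Y$ as soon as its value at $A$ is $O(q^{-\delta}Y)$.
* Multiplying each $c$ and $D$ by $1+O(q^{-1/2})$ changes the sum by an amount $\prec$ its value at $A$.

We use the following known results.

**Clifford theory** [Is, Chapters 6 and 11]. If $P$ is normal in a finite group $Y$, then
$$\zeta_Y(s)=\sum_{\chi\in\operatorname{Irr}P}[Y:Y_\chi]^{-1-s}\sum_{\psi\in\operatorname{Irr}(Y_\chi|\chi)}\psi(1)^{-s}.$$
The same formula counts the characters lying over any $Y$-stable subset of $\operatorname{Irr}P$. The ratios $\psi(1)/\chi(1)$ are the degrees of the irreducible projective representations of $Y_\chi/P$ attached to an obstruction class $o(\chi)\in H^2(Y_\chi/P,\mathbb C^\times)$. The order of $o(\chi)$ divides each of these ratios.

**The orbit method** (see [Ja] and [AKOV1, §§2–3]). It applies to finite $p$-groups of class less than $p$. It also applies to sufficiently deep principal congruence subgroups of $G(\mathbb Z_p)$ for every $p$, and to the first congruence subgroup of $G(W(k))$ for large $p$. For these groups, irreducible characters correspond bijectively to coadjoint orbits $\Omega$ in the Pontryagin dual of the Lie ring. The character attached to $\Omega$ is $|\Omega|^{-1/2}\sum_{\lambda\in\Omega}\lambda\circ\log$.

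**Hadas's theorem** [Ha]. For fixed $m$ and large $p$, the groups $G(W(k)/p^m)$ and $G(k[t]/t^m)$ have the same representation zeta function.

**Definable sets** [CDM]. Consider a family of sets defined over finite fields by one formula in the language of rings. Its nonempty members have cardinality $\mu q^a(1+O(q^{-1/2}))$. The pair $(a,\mu)\in\mathbb Z_{\ge0}\times\mathbb Q_{>0}$ takes finitely many values and depends definably on the parameters.

Call a function $c(k)$ *elementary* if it depends only on the truth in $k$ of finitely many sentences. By [Ax], $c(\mathbb F_p)$ is then, for almost all $p$, a class function of the Frobenius at $p$ in a fixed finite Galois extension of $\mathbb Q$.

**Uniformity.** The algebraic groups in §§4–5 arise from one fixed group scheme by boundedly many operations, with parameters in schemes of finite type. The operations are taking stabilizers, centralizers, normalizers, identity components, unipotent radicals and Levi factors, and taking derived groups of reductive groups and their simply connected covers.

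At a generic point of characteristic zero of the parameter scheme, each operation can be performed, and the result spreads out to an open neighbourhood. By noetherian induction, after discarding finitely many primes, the groups form finitely many smooth families. We call these *bounded families*.

In a bounded family, dimensions and numbers of components are bounded, and only finitely many root data occur. The groups of $k$-points and their images under the covering maps are uniformly definable. The following facts also spread out from characteristic zero:

* stabilizers are smooth;
* Levi decompositions exist over the ground field;
* unipotent subgroups are connected and are the exponentials of their Lie algebras.

## 3. The exponent $A$

Let $O$ be $W(k)$ or $k[[t]]$, with fraction field $F$. For $x\in\mathfrak g^*(F)$, let $2b(x)$ be the colength in $\mathfrak g(O)$ of
$$\{y\in\mathfrak g(O):x([y,\mathfrak g(O)])\subset O\}.$$
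This depends only on $x$ modulo $\mathfrak g^*(O)$, and for power series it agrees with the definition in §1. By the theory of elementary divisors,
$$b(x)=\max_I\big(-\operatorname{val}\operatorname{Pf}_I(B_x)\big),$$
where $\operatorname{Pf}_I$ runs over the principal Pfaffians, including $\operatorname{Pf}_\emptyset=1$. Since $\mathfrak g$ is perfect away from finitely many primes, the Pfaffians of size two span the linear forms on $\mathfrak g^*$. So $b(x)$ is at least the level of $x$. Put
$$I_k(s)=\sum_{x\in\mathfrak g^*(F)/\mathfrak g^*(O)}q^{-(s+2)b(x)}=\int_{\mathfrak g^*(F)}q^{-(s+2)b(x)}\,dx .$$

**Proposition 3.1.** *The maximum defining $A$ is attained, for only finitely many $b$, and $A>0$. The series $I_k$ is the same for both choices of $O$. There is $A_0\in[0,A)$ such that:*

1. *$I_k(\sigma)=O_\sigma(1)$ for $\sigma>A_0$;*
2. *for every prime $p$, the series $\zeta_{G(\mathbb Z_p)}$ converges for $\Re s>A_0$.*

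*Proof.* The nonempty Pfaffians embed $\mathfrak g^*_{\mathbb Q}$ as a closed subvariety of an affine space. Resolve its projective closure. This gives a smooth projective compactification of $\mathfrak g^*_{\mathbb Q}$ whose boundary $\bigcup D_i$ has simple normal crossings. The hyperplane at infinity pulls back to $\sum N_iD_i$, with all $N_i\ge1$. Write $\operatorname{div}(dx)=-\sum\rho_iD_i$.

Let $D_J^\circ$ be the locus of points lying on exactly those $D_i$ with $i\in J$. For large $p$, an $O$-point meeting each $D_i$ with multiplicity $n_i$ has $b(x)=\sum n_iN_i$. We integrate in local coordinates on each residue disc, as in Denef's formula [De]. The number of classes $x$ with $b(x)=b$ is then
$$\sum_{\sum n_iN_i=b}q^{-d}\,|D_J^\circ(k)|\,(q-1)^{|J|}\,q^{\sum n_i(\rho_i-1)},\qquad J=\{i:n_i>0\}.\tag{1}$$
This is the same for both choices of $O$.

By Lang–Weil, $\dim X_b$ is the maximum of $\sum n_i(\rho_i-1)$ over the terms of (1) with $D_J^\circ\ne\emptyset$. Hence
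$$1+\dim X_b\le b\max_i\rho_i/N_i ,$$
with equality exactly when $b=N_i$ for a maximizing $i$. Thus $A=\max_i\rho_i/N_i-2$. The regular elements of level one form a set of dimension $d>2b$, so $A>0$.

Let $A_0$ be the larger of $0$ and $\max_i(\rho_i-1)/N_i-2$. Then $A_0<A$. Summing the geometric series in (1) proves the first assertion.

Now let $p$ be any prime. Cover the $\mathbb Q_p$-points of the compactification by finitely many compact charts. On each chart the integrand is comparable to $\prod|y_i|^{(\sigma+2)N_i-\rho_i}dy$. So the integral converges for $\sigma>A_0$. By the orbit method, it is a constant multiple of the zeta function of a deep principal congruence subgroup [AKOV1, Proposition 3.1]. The abscissa of convergence is a commensurability invariant, which proves the second assertion. ∎

Call a geometric component of $X_b$, $b\geq 1$, *critical* if its dimension is $(A+2)b-1$. Let $\nu_b(k)$ be the number of critical components of $X_b$ fixed by the Frobenius of $k$, and let $\nu(k)=\sum_b\nu_b(k)$.

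Fix $\varepsilon>0$ with $A-2\varepsilon>A_0$. Fix $m\ge2$ exceeding every $b$ for which $X_b$ has a critical component, and satisfying $(m-1)\varepsilon\ge2d+2$. Let $H$ be the connected jet group with $H(k)=G(k[t]/t^m)$. The residue pairing identifies $\mathfrak h^*$ with the classes $x$ of level at most $m$, and the two definitions of $b$ agree.

**Lemma 3.2.** *We have*
$$\zeta_{G(W(k))}-\zeta_{H(k)}\prec q^{-1},\qquad \omega_H(s)-1-\sum_b\nu_b(k)q^{-1-b(s-A)}\prec q^{-1}.$$

*Proof.* Let $G^j$ denote the principal congruence subgroups of $G(W(k))$. The characters of the Lie ring $p\mathfrak g(O)$ of $G^1$ are indexed by $x\in\mathfrak g^*(F)/p^{-1}\mathfrak g^*(O)$. The orbit of $x$ has size $q^{2b(p^2x)}$. Hence $\zeta_{G^1}=q^dI_k$, and an irreducible character of $G^1$ that is nontrivial on $G^m$ has degree at least $q^{m-1}$.

At most $|G(k)|\ll q^d$ irreducible characters of $G(W(k))$ lie over such a character, and none has smaller degree. So for $\Re s\ge A-\varepsilon$, the characters of $G(W(k))$ that are nontrivial on $G^m$ contribute
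$$\ll q^{2d-(m-1)\varepsilon}I_k(A-2\varepsilon)\ll q^{-2}.$$
Hadas's theorem now gives the first assertion.

Similarly, the terms of $\omega_H$ with $b>m$ contribute $O(q^{-2})$. Lang–Weil, applied to $X_1,\dots,X_m$, gives the second assertion. ∎

## 4. Reductive groups over finite fields

### Simple groups

The following lemma is a variant of estimates of Liebeck and Shalev [LiSh].

**Lemma 4.1.** *Let $L$ be simply connected and absolutely simple over $k$, of rank $r$, with $\kappa$ positive roots. The nontrivial irreducible characters of $L(k)$ split into boundedly many sets. Each set has $O(q^a)$ members, of degree $\asymp q^b$, where $a,b$ are integers satisfying*
$$a\geq0,\qquad 1\le b\le\kappa,\qquad (a+1)/b\le(r+1)/\kappa .$$
*Equality in the last inequality occurs only for the following sets.*

* *The regular set: $q^r(1+O(q^{-1}))$ characters of degree $q^\kappa(1+O(q^{-1}))$.*
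* *In type $A_r$ with $r\ge2$: a set of $q+O(1)$ characters of degree $q^r(1+O(q^{-1}))$.*

*Likewise, $\mathfrak l^*\setminus\{0\}$ splits into boundedly many varieties of dimension $a+2b$ on which $b(f)=b$, subject to the same inequalities. Equality occurs for exactly one geometrically irreducible variety in each of the two cases above.*

*Proof.* We use Lusztig's Jordan decomposition of characters [DM, Chapter 13]. Consider semisimple classes of the dual group whose connected centralizer has root system $\Psi$. There are $O(q^a)$ of them, where $a=r-\operatorname{rk}\Psi$. Each gives boundedly many characters, of degrees $\asymp q^b$ with $\kappa-|\Psi^+|\le b\le\kappa$.

Let $h=2\kappa/r$ be the Coxeter number. If $a=0$, the Landazuri–Seitz bounds [LS] give $b\ge h/2>\kappa/(r+1)$.

Suppose $a\ge1$. Then $\Psi$ lies in a proper Levi subsystem of the same rank. For $r\geq2$, the largest Coxeter number $h'$ of a proper connected subdiagram is as follows.

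| | $A_r$ | $B_r,C_r$ | $D_r$ | $E_6$ | $E_7$ | $E_8$ | $F_4$ | $G_2$ |
|---|---|---|---|---|---|---|---|---|
| $h$ | $r+1$ | $2r$ | $2r-2$ | 12 | 18 | 30 | 12 | 6 |
| $h'$ | $r$ | $2r-2$ | $2r-4$ | 8 | 12 | 18 | 6 | 2 |

In every case $h'\le hr/(r+1)$. Therefore $|\Psi^+|\le(r-a)\kappa/(r+1)$, and so $b\ge(a+1)\kappa/(r+1)$.

Equality forces either $\Psi=\emptyset$ or $\Psi=A_{r-1}\subset A_r$. In the first case, take the classes with connected centralizer. The other classes number $O(q^{r-1})$ and form a separate set. In the second case there are $q+O(1)$ classes, their centralizers are connected, and only the semisimple character of each series has $b=r$.

For $\mathfrak l^*\cong\mathfrak l$, sort elements by the centralizer of the semisimple part and the orbit of the nilpotent part. The same computation applies, since a nonzero nilpotent orbit has dimension at least $2h^\vee-2\ge h$, where $h^\vee$ is the dual Coxeter number. ∎

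We record two consequences. First, every nonregular set has $a<br/\kappa$, and hence
$$a-Ab<\max(0,\,r-A\kappa).\tag{2}$$

Second, the regular elements of level one show that $A\ge(r+1)/\kappa$ for each geometric simple factor of $G$. So a $k$-simple factor of $G$ obtained by restriction of scalars from $\mathbb F_{q^e}$ contributes $1+O(q^{-e})$ to both $\zeta_{G(k)}(A)$ and $\omega_G(A)$. It follows that, up to errors $\prec q^{-1}$, both $\zeta_{G(k)}(s)$ and $\omega_G(s)$ equal
$$1+\sum_L\big(q^{r-\kappa s}+\epsilon_Lq^{1-rs}\big).\tag{3}$$
Here $L$ runs over the absolutely simple $k$-factors of $G$ with $(r+1)/\kappa=A$. We put $\epsilon_L=1$ in type $A_r$ with $r\ge2$, and $\epsilon_L=0$ otherwise. The number of such factors of each type is an elementary function of $k$.

### Disconnected groups

Let $R$ range over a bounded family of $k$-groups with $R^\circ$ reductive. Let $z$ be the dimension of the centre of $R^\circ$. Let $L_i$ be the $k$-simple factors of $R^\circ$, with absolute rank $r_i$ and $\kappa_i$ positive roots. For a semisimple group $L$, let $L^+\subset L(k)$ be the image of the $k$-points of its simply connected cover $\tilde L$.

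For a set $J$ of indices, put $r_J=\sum_{i\in J}r_i$, $\kappa_J=\sum_{i\in J}\kappa_i$ and $L=\prod_{i\notin J}L_i$. A *subgroup of type $J$* is a Levi subgroup $M=TL$, where $T$ is a maximal $k$-torus of $R^\circ$. By Steinberg's count of rational maximal tori, there are $q^{2\kappa_J}$ such subgroups. Define
$$Z=Z(M)^\circ,\qquad C=C_R(Z),\qquad Q_M=C(k)/L^+,\qquad \iota_M=[R(k):R^\circ(k)C(k)].$$

We have $C\cap R^\circ=M$. The image of $Z(k)$ in $Q_M$ is central of bounded index. So $|Q_M|\asymp q^{z+r_J}$, and the character degrees of $Q_M$ are bounded.

**Proposition 4.2.** *Put $Y=q^z\prod_i(1+q^{r_i-A\kappa_i})$. Then*
$$\zeta_{R(k)}(s)-\sum_J\ \sum_{M\text{ of type }J}q^{-(s+2)\kappa_J}\,\iota_M^{-1-s}\,\zeta_{Q_M}(s)\prec Y .$$
*Moreover $\zeta_{R(k)}(A)\asymp Y\asymp\omega_R(A)$, and the semisimple elements of $\mathfrak r^*$ contribute $\gg Y$ to $\omega_R(A)$.*

*Proof.* The assertions about $\omega_R$ follow from Lemma 4.1 and (2). For the lower bound, use the elements that are zero or regular semisimple on each simple factor. The estimate $\zeta_{R(k)}(A)\asymp Y$ follows from the displayed formula, which we now prove. Put $P=R^\circ(k)$.

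*Step 1: discarding nonregular characters.* The map $Z(R^\circ)^\circ(k)\times\prod\tilde L_i(k)\to P$ has bounded kernel, and its image is normal of bounded index. Say that $\chi\in\operatorname{Irr}P$ has type $J$ if $J$ is the set of $i$ for which $L_i^+$ acts nontrivially.

By (2), the characters lying over a nontrivial nonregular character of some $\tilde L_i(k)$ contribute $\prec Y$. The remaining characters of type $J$ have degree $\asymp q^{\kappa_J}$.

*Step 2: generic characters.* Let $M$ have type $J$. The group $M(k)/L^+$ is abelian. Call a character $\theta$ of this group *generic* if its stabilizer in $N_R(M)(k)$ lies in $C(k)$.

An element $n\in N_R(M)(k)\setminus C(k)$ induces one of boundedly many nontrivial automorphisms of $Z$. If $n$ fixes $\theta$, then $\theta$ kills $\{y^{-1}nyn^{-1}:y\in Z(k)\}$. This group has order $\gg q$ modulo $L^+$. So all but a proportion $O(q^{-1})$ of the characters $\theta$ are generic.

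Two subgroups of type $J$ that share a maximal torus are equal. The Mackey formula for Lusztig induction, which holds for $q>2$ [BM], therefore reduces to
$$\langle R_M^{R^\circ}\theta,R_{M'}^{R^\circ}\theta'\rangle=|\{g\in P:{}^g(M',\theta')=(M,\theta)\}|\,/\,|M(k)| .$$
So for generic $\theta$, the character $\chi_\theta=\pm R_M^{R^\circ}\theta$ is irreducible, and it determines $(M,\theta)$ up to $P$-conjugacy among pairs of type $J$. Its degree is $[P:M(k)]_{p'}=q^{\kappa_J}(1+O(q^{-1}))$. It arises from exactly $[P:M(k)]=q^{2\kappa_J}(1+O(q^{-1}))$ such pairs.

Recall that $R_M^{R^\circ}$ is defined by the cohomology of
$$\mathcal Y=\{y\in R^\circ:y^{-1}\mathrm{Fr}(y)\in V\}.$$
Here $V$ is the unipotent radical of a parabolic subgroup with Levi factor $M$, and this parabolic is defined by a cocharacter of $Z$. The image of $y\in\mathcal Y$ in the adjoint group of $L$ is rational, so $y$ normalizes $L^+$. The left and right $L^+$-orbits on $\mathcal Y$ therefore coincide, and $\chi_\theta$ is trivial on $L^+$. Its degree then shows that it has type exactly $J$.

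By these counts, the sum of $\chi_\theta(1)^2$ over the distinct generic characters of type $J$ is $|P/L^+|(1+O(q^{-1}))$. Thus only $O(q^{z+r_J-1})$ other characters of type $J$ survive Step 1, and they contribute $\prec Y$. Since $[R(k):P]$ is bounded, it remains to count the characters of $R(k)$ lying over generic characters.

*Step 3: Clifford theory.* Let $C_\theta$ be the stabilizer of a generic $\theta$ in $C(k)$. By Step 2, the stabilizer of $\chi_\theta$ in $R(k)$ is $PC_\theta$. It has index $\iota_M[C(k):C_\theta]$. Put $\Pi=PC_\theta/P=C_\theta/M(k)$.

The group $C$ centralizes $Z$, so it normalizes $V$. Hence the fibre product $PC_\theta\times_\Pi C_\theta$ acts on $\mathcal Y$ by $y\mapsto gyc^{-1}$. Its normal subgroup $P\times M(k)$ has the invariant character $\chi_\theta\otimes\theta^{-1}$, with obstruction class $o(\chi_\theta)o(\theta)^{-1}\in H^2(\Pi,\mathbb C^\times)$.

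The order of this class divides the multiplicity of the character in each $H^i_c(\mathcal Y)$. The alternating sum of these multiplicities is $\pm1$. Therefore $o(\chi_\theta)=o(\theta)$.

Now compare the Clifford formulae for $P\lhd R(k)$ and for $M(k)/L^+\lhd Q_M$. The term of $\chi_\theta$ in the first equals $\iota_M^{-1-s}\chi_\theta(1)^{-s}$ times the term of $\theta$ in the second. Sum over the generic pairs $(M,\theta)$ with weight $[P:M(k)]^{-1}$. Restoring the nongeneric $\theta$ changes the sum by $\prec Y$. This gives the formula. ∎

## 5. The leading term of the local factors

**Theorem 5.1.** *There are finitely many integers $b_j\ge1$, rational numbers $d_j>0$ and elementary functions $c_j(k)\in\mathbb Q_{\ge0}$ such that*
$$\zeta_{G(W(k))}(s)-1-\sum_jc_j(k)\,d_j^{-s}q^{-1-b_j(s-A)}\prec q^{-1}.$$
*If $\nu(k)>0$, then some $c_j(k)$ is positive.*

*Proof.* By Lemma 3.2, we may work with $H(k)$. We decompose $\zeta_{H(k)}$ and $\omega_H$ in parallel.

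*Step 1: the recursion.* Consider triples $(S,U,\Omega)$ defined over $k$. Here $S\subset H$ is a subgroup, $U\lhd S$ is unipotent, and $\Omega\subset\mathfrak u^*$ is an $S$-stable coadjoint $U$-orbit.

By Lang's theorem, $\Omega(k)$ is a single $U(k)$-orbit, of size $q^{\dim\Omega}$. Fix a nontrivial additive character of $k$. The orbit method then attaches a character $\rho_\Omega$ of $U(k)$ to $\Omega$. Let $\zeta_{S,\Omega}$ be the part of $\zeta_{S(k)}$ lying over $\rho_\Omega$. Let $\omega_{S,\Omega}$ be the part of $\omega_S$ with $f|_{\mathfrak u}\in\Omega$.

Let $U'$ be the unipotent radical of $S$. Let $\Omega'$ run over the coadjoint $U'$-orbits that are defined over $k$ and restrict to $\Omega$. Let $S'=\operatorname{Stab}_S\Omega'$. Then
$$\zeta_{S,\Omega}=\sum_{\Omega'}[S(k):S'(k)]^{-1-s}\zeta_{S',\Omega'},\qquad \omega_{S,\Omega}=\sum_{\Omega'}q^{-(1+s)\dim(S/S')}\omega_{S',\Omega'}.\tag{4}$$

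The first identity is Clifford theory. For the second, let $f|_{\mathfrak u'}\in\Omega'$ and $f'=f|_{\mathfrak s'}$, and take orthogonals with respect to $B_f$. Then $\mathfrak s'=\mathfrak u'+\mathfrak u'^\perp$. Its orthogonal is $\mathfrak s_f+(\mathfrak u'\cap\mathfrak u'^\perp)$, which lies in $\mathfrak s'$. Hence
$$\mathfrak s'_{f'}=\mathfrak s'^\perp=\mathfrak s_f+(\mathfrak u'\cap\mathfrak u'^\perp).\tag{5}$$
Comparing dimensions gives $b(f)=b(f')+\dim(S/S')$. Each $f'$ has $q^{\dim(S/S')}$ extensions to $\mathfrak s$. This proves (4).

Call a triple *terminal* if $U$ is the unipotent radical of $S$. If $\dim S'=\dim S$, then $(S',U',\Omega')$ is terminal. So every chain of triples starting from $(H,1,0)$ reaches a terminal triple within $\dim H+1$ steps. We stop each chain there.

*Step 2: terminal triples.* Let $(S,U,\Omega)$ be terminal, and put $\dim\Omega=2e$. Choose $\lambda\in\Omega(k)$. Since $S=US_\lambda$, there is a Levi decomposition $S=R\ltimes U$ with $R$ fixing $\lambda$. We claim that
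$$\zeta_{S,\Omega}(s)=q^{-es}\zeta_{R(k)}(s),\qquad\omega_{S,\Omega}(s)=q^{-es}\omega_R(s).\tag{6}$$

For $f=(\mu,\lambda)\in\mathfrak r^*\oplus\mathfrak u^*$, the spaces $\mathfrak r$ and $\mathfrak u$ are $B_f$-orthogonal. So $b(f)=e+b(\mu)$ and $\mathfrak s_f=\mathfrak r_\mu\oplus\mathfrak u_\lambda$. As $\Omega(k)$ consists of $q^{2e}$ conjugates of $\lambda$, this gives the second identity.

For the first, it suffices to show that $o(\rho_\Omega)\in H^2(R(k),\mathbb C^\times)$ vanishes on every Sylow subgroup. For primes other than $p$, this is the coprime extension theorem.

For the prime $p$, let $\tilde L$ be the simply connected cover of the derived group of $R^\circ$. A Sylow $p$-subgroup of $\tilde L(k)$ maps isomorphically onto one of $R(k)$. Also $H^2(\tilde L(k),\mathbb C^\times)=0$ for $p\ge5$ [St]. So the class vanishes on a Sylow $p$-subgroup too, which proves (6).

Consequently, a chain $\tau$ ending at $(S,U,\Omega)$ contributes
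$$Z_\tau(s)=[H(k):S(k)]^{-1-s}q^{-es}\zeta_{R(k)}(s),\qquad W_\tau(s)=q^{-(1+s)\dim(H/S)-es}\omega_R(s)\tag{7}$$
to $\zeta_{H(k)}$ and $\omega_H$ respectively. Here
$$[H(k):S(k)]=\frac{q^{\dim(H/S)}}{[R(k):R^\circ(k)]}\,(1+O(q^{-1})).\tag{8}$$
By Proposition 4.2, $Z_\tau(A)\asymp W_\tau(A)$.

The chain whose first orbit $\Omega'$ is zero contributes $\zeta_{G(k)}$ and $\omega_G$, which are described by (3). Call all other chains *deep*. They account for the $f\in\mathfrak h^*(k)$ of level at least two. By Lemma 3.2,
$$\sum_{\tau\text{ deep}}Z_\tau(A)\asymp\sum_{\tau\text{ deep}}W_\tau(A)\ll q^{-1}.\tag{9}$$
For a deep chain we have $\dim(H/S)+e\ge1$. Indeed, taking $\mu=0$ shows that this number equals $b(f)$ for a nonzero $f$.

*Step 3: counting.* Parametrize a chain by a $k$-point in each of its orbits, giving each point the weight $q^{-\dim\Omega'}$. Apply Proposition 4.2 and (8). Up to an error $\prec q^{-1}$, the deep chains contribute
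$$\sum_{y\in\mathcal D(k)}q^{-u(y)-b(y)s}\,\gamma(y)^{-1-s}\,\zeta_{Q_y}(s).\tag{10}$$
The definable set $\mathcal D$ records the chosen points and the subgroup $M$. The functions
$$u\in\mathbb Z,\qquad b=\dim(H/S)+e+\kappa_J\ge1,\qquad\gamma=\iota_M/[R(k):R^\circ(k)]$$
are definable and take finitely many values. The groups $Q_y=Q_M$ are quotients of uniformly definable groups, and their character degrees are at most a constant $D$.

Let $n_i(y)$ be the number of irreducible characters of $Q_y$ of degree $i$. We recover these numbers from Frobenius's formula, a device also used in [Ha]. For $1\le g\le D$,
$$\sum_{i=1}^Dn_i(y)\,i^{2-2g}=|Q_y|^{1-2g}\,\Big|\Big\{(x_l,x_l')\in Q_y^{2g}:\prod_l[x_l,x_l']=1\Big\}\Big|.$$
The left side is $\asymp q^{z+r_J}$. By [CDM], the right side is therefore $(\mu_g+O(q^{-1/2}))q^{z+r_J}$, where $\mu_g\in\mathbb Q$ takes finitely many values and depends definably on $y$.

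The matrix $(i^{2-2g})$ is an invertible Vandermonde matrix independent of $k$. So each $n_i(y)$ has an estimate of the same form, with a nonnegative rational leading coefficient.

Partition $\mathcal D$ into finitely many definable pieces on which all these data are constant, and apply [CDM] to each piece. Up to an error $\prec q^{-1}$, the sum (10) becomes a finite sum
$$\sum_jc_j(k)\,d_j^{-s}q^{a_j-b_js}$$
with $c_j$ elementary, rational and nonnegative.

By (9), every term that is nonzero for large $q$ has $a_j-b_jA\le-1$. The terms with strict inequality are $\prec q^{-1}$. Adding (3) gives the required expansion.

Finally, suppose $\nu(k)>0$. Then $\omega_H(A)-1\gg q^{-1}$. By (3) and (9), also $\zeta_{H(k)}(A)-1\gg q^{-1}$. So some $c_j(k)$ is positive. ∎

## 6. Proof of Theorem A

Apply §§3–5 to $\mathbf G=\operatorname{Res}_{K/\mathbb Q}G$. Its complex Lie algebra is a sum of copies of $\mathfrak g$, so its exponent is $A=A(\mathfrak g)$.

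### The Euler product

By [LL, Theorem 3.3 and Proposition 4.6], some finite-index subgroup $\Delta\subset\Gamma$ has pro-algebraic completion $\mathbf G(\mathbb C)\times\widehat\Delta$. So the identity component of the pro-algebraic completion of $\Gamma$ maps isomorphically onto $\mathbf G(\mathbb C)$, under the map induced by $\Gamma\subset\mathbf G(\mathbb C)$. This map splits the completion as $\mathbf G(\mathbb C)\times\widehat\Gamma$.

Choose an open normal subgroup of $\widehat\Gamma$ meeting the congruence kernel trivially. By strong approximation, for large $p_0$ the group $\prod_{p>p_0}\mathbf G(\mathbb Z_p)$ is a direct factor of the congruence completion and lies in the image of that subgroup. It therefore lifts to a normal subgroup of $\widehat\Gamma$, and
$$\widehat\Gamma\cong\Gamma_0\times\prod_{p>p_0}\mathbf G(\mathbb Z_p).$$
Here $\Gamma_0$ is commensurable with a finite product of groups $G(O_v)$.

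By Proposition 3.1, $\zeta_{\Gamma_0}$ has abscissa at most $A_0<A$. By [LL, Theorem 5.1], $\zeta_{\mathbf G(\mathbb C)}$ has abscissa $\max r/\kappa<A$, the maximum being over the simple factors.

Let $M_p(s)$ be the sum over $j$ in Theorem 5.1, for $k=\mathbb F_p$. Then
$$\zeta_{\mathbf G(\mathbb Z_p)}(s)e^{-M_p(s)}-1\prec p^{-1}.$$
So the product of the functions $\zeta_{\mathbf G(\mathbb Z_p)}e^{-M_p}$ converges locally uniformly in a strip about $\Re s=A$. It follows that $\zeta_\Gamma$ converges for $\Re s>A$. In the right half of the strip,
$$\zeta_\Gamma(s)=\Phi_0(s)\exp\Big(\sum_jd_j^{-s}\sum_{p>p_0}c_j(\mathbb F_p)\,p^{-1-b_j(s-A)}\Big),$$
where $\Phi_0$ is holomorphic in the whole strip and $\Phi_0(A)>0$.

Expand the class function $c_j(\mathbb F_p)$ in irreducible Artin characters. The $L$-functions of the nontrivial characters are holomorphic and nonzero on $\Re z\ge1$, and so is $(z-1)\zeta(z)$. Hence
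$$\sum_{p>p_0}c_j(\mathbb F_p)p^{-z}+\bar c_j\log(z-1)$$
is holomorphic near $\Re z\ge1$. Here $\bar c_j\in\mathbb Q_{\ge0}$ is the mean of $c_j(\mathbb F_p)$ over the primes.

By Chebotarev's theorem, $\nu(\mathbb F_p)>0$ for a set of primes of positive density. So some $\bar c_j$ is positive. This proves parts 1 and 2, with
$$w(s)=\sum_j\bar c_jd_j^{-s}.\tag{11}$$

### The Tauberian step

Since the exponent $w(s)$ varies with $s$, we include the required version of the Wiener–Ikehara argument.

Put $u(t)=e^{-\alpha t}R_{e^t}(\Gamma)$, which vanishes for $t<0$. Its Laplace transform is
$$\frac{\zeta_\Gamma(\alpha+z)}{\alpha+z}=z^{-\beta}\,e^{-(w(\alpha+z)-\beta)\log z}\,\frac{\Phi(\alpha+z)}{\alpha+z}.$$
Expand at $z=0$ to an order exceeding $\beta+2$. The transform becomes a finite real linear combination of terms $z^{j-\beta}(\log z)^l$ with $0\le l\le j$, plus a function that is $C^1$ on $\Re z\ge0$.

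Write $(\gamma-1)!$ for Euler's gamma function at $\gamma$. The Laplace transform of $1_{t\ge1}\,t^{\gamma-1}/(\gamma-1)!$ differs from $z^{-\gamma}$ by a function that is entire in $(z,\gamma)$. Differentiating in $\gamma$ handles the logarithmic terms. We obtain a function $v$, supported on $[1,\infty)$, with
$$v(t)\sim ct^{\beta-1},\qquad c=\frac{\Phi(\alpha)}{\alpha\,(\beta-1)!}>0,$$
such that the Laplace transform of $u-v$ is $C^1$ on $\Re z\ge0$.

Let $\varphi\ge0$ be a Schwartz function with $\int\varphi=1$ and compactly supported Fourier transform. Apply Fourier inversion to $(e^{-\epsilon t}(u-v))*\varphi$, and let $\epsilon\downarrow0$, using monotone convergence for $u$. One integration by parts gives $((u-v)*\varphi)(t)=O(1/t)$. Since $\beta>0$, it follows that
$$(u*\varphi)(t)\sim ct^{\beta-1}.$$

Given $0<\eta<1$, dilate $\varphi$ so that $\int_{|y|>\eta}(1+|y|)^{|\beta-1|}\varphi(y)\,dy\le\eta$. Since $R_N$ is nondecreasing, $u(t+y)\ge e^{-\alpha y}u(t)$ for $y\ge0$. Hence
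$$(u*\varphi)(t+\eta)\ge(1-\eta)e^{-2\alpha\eta}u(t).$$
This gives $\limsup u(t)/t^{\beta-1}\le c$. In particular, $u(t)\ll(1+|t|)^{\beta-1}$.

Using that bound for the tails of the convolution, we get
$$(u*\varphi)(t-\eta)\le e^{2\alpha\eta}u(t)+O(\eta t^{\beta-1}),$$
with a constant independent of $\eta$. So $\liminf u(t)/t^{\beta-1}\ge c$. This proves part 3. ∎

## 7. Proof of Theorem B

In this section write $\alpha_n=A(\mathfrak{sl}_n)$, with $\alpha_1=0$. For $\mathfrak{sl}_2$ we have $\dim X_b=3b$, so $\alpha_2=2$. Theorem A and the bounds from [LL, Bu] quoted in §1 give
$$1/15\le\alpha_n\le2\qquad(n\ge2).\tag{12}$$
For $n\ge3$, all $\Sigma$-arithmetic subgroups of $\mathrm{SL}_n(K)$ have CSP [BMS].

Work over an algebraically closed field, with power series ring $O$ and Laurent series field $F$. The trace form identifies points of $X_b$ with matrices in $M_n(F)$, modulo $M_n(O)$ and scalars. Call a point *decomposable* if it is $\mathrm{GL}_n(O)$-conjugate to the class of a block diagonal matrix $x_1\oplus x_2$ with two nonempty blocks. These points form a constructible set $X_b^{\rm dec}$. Define, in characteristic zero,
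$$\mathcal N=\{n\ge32:\ \dim X_b^{\rm dec}<(\alpha_n+2)b-1\text{ for all }b\ge1\}.$$

**Lemma 7.1.** *The set $\mathcal N$ meets $(N,901N]$ for every integer $N\ge31$.*

*Proof.* Let $\Lambda$ be a lattice and $T$ an operator on $\Lambda\otimes F$. Let $\ell(T)$ be the colength of $\{y\in\Lambda:Ty\in\Lambda\}$. This function is subadditive. It also equals the maximum of $-\operatorname{val}$ over all minors of $T$, including the empty minor. In that form it is unchanged by finite extensions of the valued field.

We have $2b(x)=\ell(\operatorname{ad}x)$. Let $x=x_1\oplus x_2$, with blocks of sizes $n_1,n_2$. Put $b_i=b(x_i)$ and $c=\ell(T)$, where $T(y)=x_1y-yx_2$. The two off-diagonal blocks of $\operatorname{ad}x$ are dual up to sign, so
$$b(x)=b_1+b_2+c.$$

We claim that
$$n_2b_1\le n_1c,\qquad n_1b_2\le n_2c.\tag{13}$$
Over a finite extension of $F$, the matrix $x_2$ preserves a full flag. Intersecting the flag with the lattice makes $x_2$ triangular in an integral basis. Then $T$ is block triangular with diagonal blocks $x_1-\lambda_j$, where the $\lambda_j$ are the eigenvalues of $x_2$.

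Products of minors of these blocks are minors of $T$. Hence $c\ge\sum_{j=1}^{n_2}\ell(x_1-\lambda_j)$. By subadditivity, for each $j$,
$$2b_1=\ell(\operatorname{ad}(x_1-\lambda_j))\le2n_1\ell(x_1-\lambda_j).$$
This proves the first inequality in (13). The second follows by symmetry.

Let $\mathcal B\subset X_b$ be the set of block diagonal classes with given $n_1,n_2,b_1,b_2,c$. It maps to $X_{b_1}(\mathfrak{sl}_{n_1})\times X_{b_2}(\mathfrak{sl}_{n_2})$. Two points in a fibre differ by adding a scalar $\lambda\in F/O$ to $x_2$. Subadditivity gives $n_1n_2\operatorname{level}(\lambda)\le2c$. So the fibres have dimension at most $2c/(n_1n_2)$.

The orbit of a point of $\mathcal B$ has dimension $2b$, and it meets $\mathcal B$ in dimension at least $2b_1+2b_2$. The union of these orbits therefore has dimension at most
$$\dim X_{b_1}(\mathfrak{sl}_{n_1})+\dim X_{b_2}(\mathfrak{sl}_{n_2})+2c+\frac{2c}{n_1n_2}.$$

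Suppose $n\ge32$ and $n\notin\mathcal N$. Then some such union has dimension $(\alpha_n+2)b-1$, with $b\geq1$. If $b_i>0$, we have $\dim X_{b_i}\le(\alpha_{n_i}+2)b_i-1$. If $b_i=0$, then $X_{b_i}$ is a point. If $b_1=b_2=0$, both blocks are scalar and $c\ge n_1n_2$. In all cases we obtain
$$\alpha_n(b_1+b_2+c)\le\alpha_{n_1}b_1+\alpha_{n_2}b_2+\frac{3c}{n-1}.\tag{14}$$

Assume that $\mathcal N$ misses $(N,901N]$. We show by induction that $\alpha_n\le B_n:=2\sqrt{N/n}$ for $n\le901N$. For $n\le N$ this follows from (12).

For $n>N$, choose data satisfying (14), and put $u_i=n_i/n$. By induction and (13),
$$\alpha_{n_i}b_i\le B_nu_i^{-1/2}b_i\le B_n\Big(b_i+c\,\frac{\sqrt{u_i}}{1+\sqrt{u_i}}\Big).$$
By concavity, the two fractions sum to at most $2/(1+\sqrt2)<5/6$. Also $3/(n-1)\le B_n/6$. So (14) gives $\alpha_n\le B_n$.

At $n=901N$ this says $\alpha_n\le2/\sqrt{901}<1/15$, contradicting (12). ∎

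**Lemma 7.2.** *For $n\in\mathcal N$,*
$$\zeta_{\mathrm{SL}_n(W(k))}(s)-1-\gcd(n,q-1)^{2+s}\sum_b\nu_b(k)q^{-1-b(s-A)}\prec q^{-1}.$$

*Proof.* We use the chains of §5, for $G=\mathrm{SL}_n$. Since $(r+1)/\kappa=2/(n-1)<1/15\le A$, the sum in (3) is empty. So only deep chains matter.

Represent $f\in\mathfrak h^*$ by a matrix $x$, and consider the algebra
$$\mathcal E=\{y\in M_n(\bar k[t]/t^m):[x,y]\text{ is integral}\}.$$
The point $f$ is decomposable exactly when $\mathcal E$ has a nontrivial idempotent. Otherwise $\mathcal E$ is local. In that case $\mathfrak h_f$ consists of nilpotent matrices, and the semisimple elements of the stabilizer $H_f$ are the scalars $\mu_n$.

By the definition of $\mathcal N$ and Lang–Weil, the nonzero decomposable $f$ contribute $\prec q^{-1}$ to $\omega_H$.

First consider a deep chain with $\dim R>0$. If $\mathfrak h_f$ consists of nilpotent matrices, then by (5) so does every later radical along the chain. Indeed, the Lie algebra of a normal unipotent subgroup acts as zero on composition factors. The last radical contains a conjugate of $\mathfrak r_\mu$. For semisimple $\mu$, this contains the Lie algebra of a nontrivial torus. So every $f$ with semisimple $\mu$ is decomposable.

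By Proposition 4.2, these $f$ carry a fixed positive proportion of $W_\tau(A)$. Hence the deep chains with $\dim R>0$ together contribute $\prec q^{-1}$, both to $\omega_H$ and to $\zeta_{H(k)}$.

Now suppose that $R$ is finite. Its order is bounded, and so is prime to $p$. By averaging, the $R$-invariant functional $(0,\lambda)\in\mathfrak s^*$ extends to an $R$-invariant $f\in\mathfrak h^*$, which is counted by this chain. By (5), $\mathfrak h_f\subset\mathfrak s=\mathfrak u$. So $\mathcal E$ has no nontrivial idempotent, and $R\subset\mu_n$.

Conversely, the central subgroup $\mu_n$ lies in $S$ and injects into $S/U\cong R$. Hence $R=\mu_n$.

Put $g=|\mu_n(k)|=\gcd(n,q-1)$. Then $\zeta_{R(k)}=g$ and $\omega_R=1$. By (7) and (8),
$$Z_\tau-g^{2+s}W_\tau\prec W_\tau(A).$$
Sum over $\tau$ and apply Lemma 3.2. ∎

*Proof of Theorem B.* Let $n\in\mathcal N$, and let $\Gamma\subset\mathrm{SL}_n(K)$ be $\Sigma$-arithmetic. For large $p$, the Euler factor at $p$ is $\prod_{v\mid p}\zeta_{\mathrm{SL}_n(O_v)}$. By Lemma 7.2, places of degree greater than one contribute only to the error term. Formula (11) therefore becomes
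$$w_K(s)=\text{the mean, over the primes }v\text{ of }K,\text{ of }\ \nu(k_v)\gcd(n,q_v-1)^{2+s}.$$

Let $E$ be a finite Galois extension of $\mathbb Q$ that contains $\mu_n$ and over which all critical components are defined. Let $\nu_0\ge1$ be the number of these components. The primes of $K$ that split completely in $KE$ show that $n^{2+s}$ has a positive coefficient in $w_K$. So $w_K$ is not constant.

If $\zeta_\Gamma$ were meromorphic near $\alpha$, then $(s-\alpha)^{-w_K(s)}$ would be single-valued in a punctured disc. This forces $e^{2\pi iw_K(s)}\equiv1$, so $w_K$ would be constant. This contradiction proves part 1.

For part 2, note that $w_E(\alpha)=\nu_0n^{2+\alpha}$. If $\mu_n\not\subset K$, then $\gcd(n,q_v-1)<n$ on a set of positive density, so $w_K(\alpha)<\nu_0n^{2+\alpha}$.

The field $E$ is totally imaginary, say of degree $2r$. Choose a prime $l>n$ with $l\equiv1\pmod{2r}$. Let $K_0$ be the real subfield of $\mathbb Q(\mu_l)$ of degree $r$, and put $K=K_0(\sqrt{-1})$. Then $K$ is totally imaginary of degree $2r$. It does not contain $\mu_n$, because $n\nmid4l$.

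So $\mathrm{SL}_n(O_E)$ and $\mathrm{SL}_n(O_K)$ are irreducible lattices in $\mathrm{SL}_n(\mathbb C)^r$ with different exponents $\beta$. ∎

## 8. Proof of Theorem C

Suppose that $G$ is absolutely simple and that all critical components for $\mathfrak g$ have level one. The same then holds for a sum of copies of $\mathfrak g$, since a critical component of a sum is supported on one summand. By (9), the deep chains contribute $\prec q^{-1}$, and the leading term is (3).

The absolutely simple $\mathbb F_p$-factors of $\operatorname{Res}_{K/\mathbb Q}G$ correspond to the degree one primes of $K$ over $p$. Their mean number is 1. So $w=2$ in type $A_r$ with $r\ge2$, and $w=1$ otherwise.

It remains to compute $A$ and to check the hypothesis on critical components.

**Type $A_3$.** Zordan's formula [Zo] for the first congruence subgroup of $\mathrm{SL}_4(W(k))$ gives, with $T=q^{-s}$,
$$I_k(s)=\frac{1+P(q,T)}{(1-qT^3)(1-qT^4)(1-q^2T^5)(1-q^3T^6)}.$$
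Here $P\in\mathbb Z[q^{\pm1},T]$ is explicit. Each of its monomials $q^aT^b$ satisfies either $a\le0$ and $b\ge3$, or $a=1$ and $b\ge5$.

Hence $I_k(2/3)=1+2q^{-1}+O(q^{-4/3})$. By Lang–Weil, $A=2/3$ and there are exactly two critical components. Lemma 4.1 already supplies two of level one. So $\beta=2$.

**Type $B_2$.** We use centralizer "shadows", as in [AKOV3, Zo]. Let $x=t^{-l}\xi$, where $\xi=x_0+tx_1+\dots+t^{l-1}x_{l-1}$ and $x_0\ne0$. Let $\mathfrak c_j\subset\mathfrak g$ be the reduction modulo $t$ of the stabilizer of $\xi\bmod t^j$, and put $2b_j=\operatorname{codim}\mathfrak c_j$.

The theory of elementary divisors gives $b(x)=b_1+\dots+b_l$. Each $\mathfrak c_j$ lies in the centralizer of $x_0$ and has dimension 2, 4 or 6.

For $j\geq1$, fix $x_0,\dots,x_{j-1}$. Split off the part of $B_\xi$ whose elementary divisors have valuation less than $j$. This shows that $\mathfrak c_{j+1}$ is the radical of a form $B^0+B_{x_j}$ on $\mathfrak c_j$, where $B^0$ does not depend on $x_j$.

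A tangent vector to a locus of forms of constant rank vanishes on pairs of vectors in the radical. So the set of $x_j$ with given $b_{j+1}$ has dimension at most $10-\min\dim[\mathfrak c_{j+1},\mathfrak c_{j+1}]$. There are three cases.

* If $b_{j+1}=4$, the bound is at most 10.
* If $b_{j+1}=2$, then $\mathfrak c_{j+1}$ is the centralizer of a minimal nilpotent element. This is the perfect algebra $\mathfrak{sl}_2\ltimes\mathrm{Heis}_3$, so the bound is 4.
* If $b_{j+1}=3$, the bound is at most 8, because every 4-dimensional subspace $\mathfrak c\subset\mathfrak{sp}_4$ has $\dim[\mathfrak c,\mathfrak c]\ge2$.

For the last claim, Borel's fixed point theorem lets us assume that $\mathfrak c$ is stable under a Borel subgroup. If $\mathfrak c$ contains a negative root vector, it also contains a nonzero Cartan element. If it contains a nonzero Cartan element $h$, then $[\mathfrak c,\mathfrak c]$ contains the root vectors of the positive roots not vanishing on $h$, and there are at least three of these. Otherwise $\mathfrak c$ is the nilradical of the Borel subalgebra, whose derived algebra has dimension 2.

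In all three cases the bound is less than $\frac{11}4b_{j+1}$. By Lemma 4.1, the set of $x_0$ with given $b_1$ has dimension at most $\frac{11}4b_1-1$, with equality only for the regular elements.

Therefore $\dim X_b\le\frac{11}4b-1$, and equality holds only for the regular elements of level one. So $A=3/4$ and $\beta=1$. ∎
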